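\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\rt}{\mathrm{rt}}
\newcommand{\key}{\mathrm{key}}
\newcommand{\dur}{\mathrm{dur}}
\newcommand{\mst}{\mathrm{MST}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1:}}

\title{Subtours with a Parked Fleet: A Triply Logarithmic Approximation for Freeze-Tag}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A vehicle with many items to deliver can pass some of them to a sub-contractor.
If sub-contractors are available everywhere, a fastest schedule can be found by sorting.
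We consider the case where each of $n$ sub-contractors waits at a given place and starts only when another vehicle gets there.
The core of this problem is the freeze-tag problem, which asks for a binary spanning tree of minimum height in a metric space.
The best approximation ratio in the literature, $\Oh(\sqrt{\log n})$, dates from 2003.

Our main result is a deterministic polynomial-time $\Oh((\log\log\log n)^2)$-approximation algorithm for freeze-tag in arbitrary metrics.
The same ratio follows for the degree-bounded minimum diameter spanning tree problem, and for the delay in vehicle routing with subtours when the sub-contractors wait at destinations.

The algorithm assembles small fast trees into larger ones.
Either many small trees lie close together and are easy to combine, or there are so few candidates that a recursive greedy search takes only polynomial time.
\end{abstract}

\section{Introduction}

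Handing part of a load to another driver en route can shorten deliveries considerably.
Held, K\"onemann and Vygen \cite{HKV} modeled this as \emph{vehicle routing with subtours}.
They assume that any number of new vehicles can be hired at any point, and they note that this is a simplification.
Under this assumption speed alone is easy to achieve: there is a fastest schedule that starts all subtours at the depot.

In crowdsourced delivery, however, the drivers are individual people at definite places.
A schedule must then decide whom to reach first.
A nearby driver provides help early, while a distant neighborhood may provide much more help later.
This is the \emph{freeze-tag problem} of Arkin, Bender, Fekete, Mitchell and Skutella \cite{ABFMS}.
We reduce its approximation ratio from $\Oh(\sqrt{\log n})$ \cite{KLS} to $\Oh((\log\log\log n)^2)$.

\subsection{Problem definition}

An \textbf{instance} of the freeze-tag problem consists of a metric space $(M,c)$, a root $r\in M$, and a set $V$ of $n$ parked vehicles.
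Each vehicle has a position in $M$.
Positions may coincide, and $c(u,v)$ denotes the distance between the positions of $u$ and $v$.
At time 0, one additional vehicle is running at $r$.
Running vehicles drive at unit speed, and they can start any parked vehicle that they reach.
All vehicles are to be started as early as possible.

A \textbf{relay tree} $T$ is an arborescence on a subset of $V$ with out-degrees at most 2.
We write $\rt(T)$ for its root and $|T|$ for its number of vertices.
Its \textbf{height} $h(T)$ is the maximum length of a path from $\rt(T)$.
So the task is to find a relay tree on $V$ whose \textbf{makespan} $c(r,\rt(T))+h(T)$ is minimum.

In the delivery problem of \cite{HKV}, a set $P$ of items is loaded at $r$.
A \textbf{schedule} is an arborescence rooted at $r$ whose other vertices are deliveries and hand-overs.
A delivery takes time $\delta\ge1$.
A hand-over has two children and takes as much time as there are items in the smaller of its two branches.
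The \textbf{delay} is the time of the last delivery, including travel.
With a \textbf{parked fleet} $V$, we require in addition that the hand-overs take place at the positions of distinct vehicles of $V$.

\subsection{Overview of results and techniques}

Logarithms are binary, and $\log\log\log n$ is read as 1 for small $n$.

\begin{theorem}\label{main}
There is a deterministic polynomial-time $\Oh((\log\log\log n)^2)$-approximation algorithm for the freeze-tag problem.
\end{theorem}

We derive two consequences, in Section \ref{sec:deliveries} and Appendix \ref{sec:degree}.

\begin{theorem}\label{deliveries}
Consider vehicle routing with subtours and a fleet of $n$ vehicles, each parked at the destination of some item.
Given a deadline $\Delta$ that can be met, we can compute in polynomial time a schedule with delay $\Oh((\log\log\log n)^2)\Delta$ that uses no more vehicles than any schedule meeting $\Delta$.
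\end{theorem}

\begin{corollary}\label{degree}
Given $n$ points in a metric space and a degree bound $\beta_v\ge3$ for each point $v$, the minimum diameter of a spanning tree obeying these bounds can be approximated within $\Oh((\log\log\log n)^2)$ in polynomial time.
\end{corollary}

Most of the work goes into a seemingly modest task: competing with a large relay tree while starting only a small power of its number of vehicles.

\begin{theorem}\label{growth}
There is an $\alpha=\Oh((\log\log\log n)^2)$ with the following property.
Let $U\subseteq V$, and let $a\ge2$ be a power of two with $a^{4^8}\le|U|$.
Let $w$ be the minimum height of a relay tree in $U$ with $a^{4^8}$ vertices.
Then we can compute in polynomial time a relay tree in $U$ with $a-1$ vertices and height at most $\alpha w$.
\end{theorem}

We prove this in Section \ref{sec:growth} by building larger and larger relay trees, which we call \emph{crews}.
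A crew that multiplies the number of running vehicles by $2^{g+1}$ in time $pg$ has \emph{price} $p$.
We scale distances so that the optimum has constant price.

There are two ways to assemble a large crew from small ones.
If many small crews lie in a small ball, we start them in rounds.
Otherwise we chain them along the optimum tree, which requires an exhaustive search.
If there is no crowded ball at any intermediate scale, the relevant crews form a set of small doubling dimension, and the search becomes affordable.
In this way, $\Oh(\log\log\log n)$ stages cover all $\log\log n$ scales.

The difficulty is that this argument refers to itself.
To recognize a crowded ball we need cheap crews of intermediate size, and we find these only near cheap stretches of the optimum.
But the parts of a cheap stretch can be more expensive than the whole, and we cannot lose a constant factor at every scale.
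Section \ref{sec:structure} resolves this with a threshold that moves by only about $1/\log\log n$ per scale.
We construct a walk that goes back and forth in the optimum and stops only at places that obey the threshold at all scales.
Its detours add $\Oh(\log\log\log n)$ to the price in each stage.

Section \ref{sec:all} derives Theorem \ref{main} from Theorem \ref{growth}, losing only a constant factor.

\subsection{Comments on our model}

It is essential that a parked vehicle must be reached before it moves.
Otherwise every vehicle that matters could drive to the root on its own, and we would be back in the model of \cite{HKV} up to a constant factor.

In Theorem \ref{deliveries}, the vehicles stand at destinations.
This ensures that every schedule reaches all of them, which we need in Section \ref{sec:all}.
We make no claim about fleets parked elsewhere, and we bound the number of vehicles but not the travel cost.

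Our constants are chosen for convenience and are enormous.
We do not obtain a constant ratio; whether this is possible in polynomial time remains open.

\subsection{Related work}

Arkin et al.\ \cite{ABFMS} observed that repeated doubling is an $\Oh(\log n)$-approximation for freeze-tag, and they showed that a ratio below $\frac53$ is NP-hard.
They gave approximation schemes for stars with equally many vehicles per leaf and for fixed-dimensional geometric instances.
For ultrametrics they obtained the ratio $2^{\Oh(\sqrt{\log\log n})}$.
Arkin, Bender, Ge, He and Mitchell \cite{ABGHM} obtained a constant ratio for unweighted graphs with one vehicle per vertex.

The closest work is that of K\"onemann, Levin and Sinha \cite{KLS}.
They gave an $\Oh(\sqrt{\log_\beta n})$-approximation algorithm for minimum diameter spanning trees with degree bound $\beta$, and hence the ratio $\Oh(\sqrt{\log n})$ for freeze-tag.
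The journal version of \cite{ABFMS} lists no better ratio even for tree metrics.
Theorem \ref{main} improves on the bounds for general metrics, trees and ultrametrics.
Recent work has concentrated on worst-case makespans in the plane \cite{BCGH,BGH}.

We borrow several standard tools.
Tree splitting and tour splitting are used as in \cite{EGKRS} and \cite{FHK}.
The search in Lemma \ref{chain} is a recursive greedy algorithm in the tradition of Charikar et al.\ \cite{CCC} and Chekuri and P\'al \cite{CP}.
The decomposition in Lemma \ref{walk} is modeled on Riesz's rising sun lemma \cite{Riesz}.
Counting points through a chain of balls is the usual packing argument for doubling metrics \cite{GKL}.

\section{Structure of Relay Trees}\label{sec:structure}

\subsection{Notation}

A vehicle arriving at $\rt(T)$ can start all of $T$ within time $h(T)$.
Afterwards $|T|+1$ vehicles are running, all at vertices of $T$.
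Conversely, suppose that one vehicle and those it sets in motion start a set of vehicles within time $t$.
Shortcutting their routes yields a relay tree on this set of height at most $t$.
We use both directions freely.
By deleting leaves, we can reduce a relay tree to any smaller number of vertices without increasing its height.
The \textbf{diameter} of a relay tree is the largest distance in $M$ between two of its vertices.

\begin{lemma}\label{split}
A relay tree with at least $m$ vertices can be partitioned into subtrees, called \textbf{pieces}, each with at least $m$ and fewer than $3m$ vertices.
\end{lemma}

\begin{proof}
Repeatedly take a lowest vertex with at least $m$ descendants, counting itself, and cut off its subtree.
This subtree has at most $2m-1$ vertices.
Add the fewer than $m$ vertices that remain to the last piece.
\end{proof}

\subsection{Regular trees}

Every large relay tree contains a very regular structure. Let $B:=2^{112}$.

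\begin{lemma}\label{regular}
Let $H\in\mathbb{N}$, and let $T$ be a relay tree with at least $2^{484H}$ vertices and height at most $w$, where $w>0$.
Then there are a complete $B$-ary tree $S$ with levels $0,\dots,H$, whose nodes are distinct vertices of $T$, and numbers $\ell_1,\dots,\ell_H\ge0$ such that
\begin{enumerate}[(a)]
\item every node on level $j$ has distance at most $\ell_j$ from its parent;
\item $\ell_{H-s+1}+\dots+\ell_H\le 2ws/H$ for $s=1,\dots,H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D:=64B$ and $k:=4H$, so $|T|\ge(6D)^k$.

\step{Step 1}
By Lemma \ref{split}, a subtree with at least $(6D)^{i+1}$ vertices splits into more than $2D$ pieces with at least $(6D)^i$ vertices each.
Choose $D$ of them that do not contain its root, and recurse.
The roots of $T$ and of the chosen pieces are distinct and form a complete $D$-ary tree of depth $k$.
Measured in $T$, its paths from the root have length at most $w$.

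\step{Step 2}
Round each edge length of this tree up to a positive multiple of $w/k$.
Now every root-leaf path has length at most $2w$, so there are at most $\binom{2k}{k}\le4^k$ different sequences of lengths.
Keep at least $(D/4)^k$ leaves with the same sequence.

\step{Step 3}
For $j=k,\dots,1$, call a node on level $j-1$ \emph{rich} if it has at least $B$ kept children.
If at least half of the kept nodes on level $j$ have a rich parent, put $j$ into a set $I$ and keep the rich nodes.
Otherwise keep the nodes that have a kept child but are not rich.
The number of kept nodes drops by a factor of at most $2D$ or $2B$, respectively, and it ends at 1.
Hence $(2D)^{|I|}(2B)^{k-|I|}\ge(D/4)^k$.
This means $64^{|I|}\ge8^k$, so $|I|\ge2H$.

Starting at the root, select $B$ kept children on the levels in $I$ and one kept child on the other levels.
Shortcutting the other levels gives a complete $B$-ary tree of depth at least $2H$.
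It has length bounds $\ell'_1,\ell'_2,\dots$ as in (a), and they sum to at most $2w$.

\step{Step 4}
Let $j\in\{0,\dots,2H\}$ minimize $f(j):=\ell'_1+\dots+\ell'_j-2wj/H$.
Since $-2wj/H\le f(j)\le f(2H)\le-2w$, we have $j\ge H$.
Let $S$ be a subtree reaching from level $j-H$ to level $j$.
Then (b) says $f(j)\le f(j-s)$.
\end{proof}

\subsection{Walking through good levels}

Until the end of Section \ref{sec:stage}, fix such a tree $S$ with $H\ge128$, and scale distances so that $2w/H=1$.
Let $\ell(i,j):=\ell_{i+1}+\dots+\ell_j$ and $L:=\log H$.
For $1\le\rho\le H$ define the threshold
$$\theta(\rho)\ :=\ 2-\frac{\log\rho}{L}\ \in\ [1,2].$$

\begin{definition}[Good levels and blocks]
A level $j\ge s$ is \textbf{$s$-good} if $\ell(j-\rho,j)\le\theta(\rho)\rho$ for all integers $1\le\rho\le s$.
An \textbf{$s$-block} $Q$ ending on level $j$ consists of a node $\rt(Q)$ on level $j-s$ and its descendants up to level $j$.
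It is \textbf{good} if $j$ is $s$-good.
\end{definition}

By Lemma \ref{regular}(b), level $H$ is $H$-good.
Every node of a good $s$-block is within distance $2s$ of its root.

A \textbf{walk} is a sequence of levels in which consecutive levels differ by one.
A step between $i-1$ and $i$, in either direction, has length $\ell_i$.
Some moments of the walk are marked as \textbf{visits}.

\begin{lemma}\label{walk}
Let $g\ge128$ and $s\ge2g$ be integers, and let $j$ be $s$-good.
Then there is a walk in $[j-s,j]$ from $j-s$ to $j$ with $\nu$ visits, $s/g\le\nu\le2s/g$, that has the following properties.
\begin{enumerate}[(a)]
\item Its length is at most $\nu g\,(52+20\log(2L))$.
\item Let $\tau$ be the start or a visit, and let $\tau'$ be a later visit or the end.
Suppose that there are $i$ visits in $(\tau,\tau']$.
Then the level at $\tau'$ exceeds the smallest level in $[\tau,\tau']$ by at least $gi/8$.
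If $\tau'$ is a visit, it exceeds it by at least $2g$ as well.
\item Let $e$ be the level of a visit. Then $e$ is $g$-good and $e-g\ge j-s$.
For every integer $1\le\rho\le s$ there is a $\rho$-good level $e'\in[e,j]$ with $e'-\rho\ge j-s$ and $\ell(e,e')\le8\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $s$.
If $s<8g$, go from $j-s$ to $j$, mark a visit, go back, and repeat, stopping at the $\lceil s/g\rceil$-th visit.
The length is at most $4s\nu\le32g\nu$.
Property (b) holds, and so does (c) with $e'=j$.

For $s\ge8g$, define
$$x(j,s):=\max\Bigl\{\frac{\ell(j-\rho,j)}{\rho}:\ \rho\in\mathbb{N},\ \frac s2\le\rho\le\frac{3s}4\Bigr\},\qquad d(j,s):=\theta(s/4)-x(j,s),$$
and abbreviate these by $x$ and $d$.
We have $0\le x\le\theta(s/2)$, and hence $1/L\le d\le2$.
We will bound the length by $\nu g\,(52+20\log(2/d))$, which implies (a).

\step{Choosing intervals}
Start with $e:=j$. While $e>j-s/2$, choose an integer $\rho\le s/4$ as follows, and then replace $e$ by $e-\rho$.
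\begin{itemize}
\item If $e$ is not $(s/4)$-good, choose $\rho$ with $\ell(e-\rho,e)>\theta(\rho)\rho\ge(x+d)\rho$, and \emph{discard} the interval $[e-\rho,e]$.
\item Otherwise let $\rho$ be the smallest integer in $[2g,s/4]$ with $\ell(e-\rho,e)>(x-d)\rho$.
If there is none, let $\rho:=\lfloor s/4\rfloor$.
In both cases \emph{take} the interval $[e-\rho,e]$.
\end{itemize}
In the end the intervals cover $[j-s',j]$ for some $s'\in[s/2,3s/4]$.

Let $A$ be the sum of $\rho$ over the taken intervals. We claim that $A\ge\lfloor s/4\rfloor\ge s/5$.
This is clear if the case ``there is none'' occurs. Otherwise
$$xs'\ \ge\ \ell(j-s',j)\ \ge\ (x-d)A+(x+d)(s'-A),$$
so $A\ge s'/2\ge s/4$.

For each taken interval, $e$ is $\rho$-good, so induction gives a \emph{subwalk} for it.
If $\rho\ge8g$, then $[\rho/2,3\rho/4]\subseteq[2g,\rho)$, and the choice of $\rho$ gives $x(e,\rho)\le x-d$.
Therefore
$$d(e,\rho)\ \ge\ \theta(s/4)-x+d\ =\ 2d.$$
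Whether $\rho\ge8g$ or not, the subwalk thus has length at most $g\,(32+20\log(2/d))$ per visit.

\step{The walk}
A \emph{pass} goes from $j-s$ to $j$ and follows the subwalk in each taken interval.
After a pass, go straight back to $j-s$ and begin another one.
As soon as a subwalk ends and there have been at least $s/g$ visits, go straight to $j$ and stop.

A full pass has at least $A/g\ge s/(5g)$ visits, so there are at most five passes.
A subwalk has at most $s/(2g)$ visits, so $\nu\le2s/g$.
The steps outside the subwalks have total length at most $10\,\ell(j-s,j)\le20s\le20g\nu$.
This proves the length bound.

\step{Property (b)}
Suppose first that $\tau$ is the start, or that $\tau$ and $\tau'$ lie in different passes.
Then the smallest level is $j-s$, and the level at $\tau'$ is at least $j-3s/4$.
The difference is at least $s/4\ge\max\{g\nu/8,2g\}$.

Otherwise $\tau$ and $\tau'$ lie in the same pass.
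Apply (b) to the part of each subwalk that lies in $[\tau,\tau']$.
A subwalk never goes below its starting level, and the pass only ascends between subwalks.
So the bounds $gi/8$ for these parts add up.
The bound $2g$ is inherited from the subwalk containing $\tau'$.

\step{Property (c)}
Let the visit belong to the taken interval $[e_0-\rho_0,e_0]$.
The first assertion, and the second for $\rho\le\rho_0/4$, hold by induction.
For $\rho_0/4<\rho\le s/4$ take $e':=e_0$, which is $(s/4)$-good and satisfies $\ell(e,e_0)\le2\rho_0\le8\rho$.
For $\rho>s/4$ take $e':=j$.
\end{proof}

\section{Starting Many Vehicles}\label{sec:growth}

We now prove Theorem \ref{growth}.
The algorithm knows $H$ and the scaling, but not $S$.

\subsection{Chaining crews}

The next lemma says that a random sequence of crews that spreads out quickly can be turned into a relay tree.

\begin{lemma}\label{chain}
Let $\C$ be a family of disjoint crews, each with $b-1$ vertices, height at most $t$ and diameter at most $\Gamma$.
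Let $2\le k\le b/16$ and $W>0$.
Suppose that some finite random process reveals $Z_1,\dots,Z_k\in\C$ one after another, such that
\begin{enumerate}[(a)]
\item $\sum_{i=2}^{k}c(\rt(Z_{i-1}),\rt(Z_i))\le W$ always holds;
\item for all $i<j$ and $Z\in\C$, we have $\Pr[Z_j=Z]\le b^{-2(j-i)}$ conditioned on any history of the process up to $Z_i$.
\end{enumerate}
Then, given only $\C$, $k$ and $W$, we can find in $(b|\C|)^{\Oh(k)}$ steps a relay tree on vertices of these crews with at least $b^k/2-1$ vertices and height at most $k(t+\Gamma)+8W$.
\end{lemma}

\begin{proof}
We label the nodes of a complete $b$-ary tree with levels $1,\dots,k$ by crews, in depth-first order.
A node is a \emph{repeat} if an earlier node on the same level has the same label.
The \emph{cost} of a node is the distance from the root of its parent's label to the root of its own label (zero on level 1), plus $8W$ if it is a repeat.
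The \emph{value} of a node is the average, over the leaves below it, of the total cost of the path from the node to the leaf.

To process a node, try every label for it.
For each label, process its children recursively, one after another.
Keep the label, together with the labels below it, that gives the smallest value.
This takes $(b|\C|)^{\Oh(k)}$ steps.

Consider a node on level $i$, and let $F_j$ be the set of labels present on level $j$ just before the node is processed.
Let $\mathcal{H}$ be any history up to $Z_{i-1}$ in which $Z_{i-1}$ is the label of its parent; for $i=1$ the history is empty.
Put $c_j:=c(\rt(Z_{j-1}),\rt(Z_j))$ and $c_1:=0$.
We claim that the value of the node is at most
$$\E\Bigl[\,\sum_{j\ge i}\bigl(c_j+8W\cdot\mathbf{1}[Z_j\in F_j]\bigr)\Bigm|\mathcal{H}\Bigr]\ +\ 8W\sum_{i\le i'<j\le k}b^{-(j-i')}.$$
We use downward induction on $i$.
Extend $\mathcal{H}$ to a history $\mathcal{H}'$ up to $Z_i$, and consider the trial with label $Z_i$.
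When a child is processed, each $F_j$ with $j>i$ has gained at most $b^{j-i}$ labels.
By (b), this increases $\Pr[Z_j\in F_j\mid\mathcal{H}']$ by at most $b^{-(j-i)}$.
Apply the induction hypothesis to each child with $\mathcal{H}'$, add the cost of the node, and average over $\mathcal{H}'$.
This yields the claim.

So the root has value at most $W+8W\cdot2k/b\le2W$.
Hence, for at least $\frac34$ of the leaves, the path from the root costs less than $8W$.
Such a path contains no repeat.

The levels before level $j$ have at most $2b^{j-2}$ nodes, while level $j$ has $b^{j-1}$.
So at most a $2/b$ fraction of level $j$ consists of nodes that are not repeats but whose label occurs on an earlier level.
At most a $2k/b\le\frac18$ fraction of the paths contain such a node.
We are left with at least $b^{k-1}/2$ paths, and all nodes on them have distinct labels.

Now let the vehicles follow these paths.
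A vehicle arriving at a node starts its crew, and the resulting $b$ vehicles drive on to the children.
Each node takes time at most $t+\Gamma$ plus its cost.
In the end at least $b^k/2$ vehicles are running.
\end{proof}

\subsection{One stage}\label{sec:stage}

We maintain a family of crews that has a member near every good block.

\begin{definition}[Family]
A \textbf{$g$-family of price $p$} is a set $\A$ of disjoint crews, each with $2^{g+1}-1$ vertices, height at most $pg$ and diameter at most $100g$.
We require that every good $g$-block $Q$ can be assigned a crew $Z(Q)\in\A$ such that
\begin{enumerate}[(a)]
\item $c(\rt(Q),\rt(Z(Q)))\le100g$;
\item no crew is assigned to more than $2^{3g}$ blocks ending on the same level.
\end{enumerate}
\end{definition}

The assignment is used only in the analysis.

\begin{lemma}\label{stage}
Let $K$ be a power of two with $128\le K\le g$ and $G:=Kg\le H$.
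Suppose that $K=128$ or $gK^3\le\log n$.
Given a $g$-family $\A$ of price $p$, we can compute a $G$-family of price $p+\Oh(\log L)$ in polynomial time.
\end{lemma}

\begin{proof}
Let
$$\Gamma:=100g,\qquad b:=2^{g+1},\qquad \omega:=308+40\log(2L),\qquad p':=p+100+8\omega.$$
We first describe a search that tries to build one new crew from a subfamily $\A'\subseteq\A$.
It constructs families $\Z_g,\Z_{2g},\Z_{4g},\dots,\Z_G$, starting with $\Z_g:=\A'$.
The crews in $\Z_s$ will be disjoint and have $2^{s+1}-1$ vertices, height at most $p's$ and diameter at most $4s+4\Gamma$.

\step{Crowded balls}
After constructing $\Z_\rho$ with $\rho\le G/2$, check whether some vehicle has at least $2^{G+1}$ roots of $\Z_\rho$ within distance $54\rho+14\Gamma$.
If so, the union of these crews has diameter at most $116\rho+36\Gamma$.
We start them in rounds, in each of which every running vehicle starts a new crew.
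A round multiplies the number of running vehicles by $2^{\rho+1}$.
So after at most $G/\rho$ rounds we have $2^{G+1}$ of them, and we stop at exactly this number.
This gives a crew with $2^{G+1}-1$ vertices and height at most
$$\frac G\rho\,(p'\rho+116\rho+36\Gamma)\ =\ (p'+\Oh(1))\,G.$$
The search returns this crew.

\step{Chains}
If no crowded ball was found for $\rho=g,2g,\dots,s/2$, we construct $\Z_s$.
Call $Z\in\A'$ a \emph{candidate} for a vehicle $u$ if
\begin{itemize}
\item $c(u,\rt(Z))\le2s+\Gamma$, and
\item for each $\rho=g,2g,4g,\dots,s/2$, some root of $\Z_\rho$ is within distance $18\rho+7\Gamma$ of $\rt(Z)$.
\end{itemize}
Begin with $\Z_s:=\emptyset$.
For each $u$, run the algorithm of Lemma \ref{chain} with $k:=s/g$ and $W:=\omega s$ on those candidates for $u$ that are disjoint from all crews in $\Z_s$.
If it finds a tree with at least $2^{s+1}-1$ vertices and height at most $p's$, reduce it to exactly that many vertices and add it to $\Z_s$.
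Repeat until no $u$ succeeds.
The vertices of each new crew are within distance $2s+2\Gamma$ of its $u$, which gives the diameter bound.
If we arrive at a nonempty $\Z_G$, the search returns one of its crews.

\step{Running time}
For a candidate $Z$ for $u$, let $z_\rho$ be the root of $\Z_\rho$ from the definition, where we choose $z_g=\rt(Z)$.
Then $c(u,z_{s/2})\le22(s/2)+8\Gamma$ and $c(z_{2\rho},z_\rho)\le54\rho+14\Gamma$.
As there is no crowded ball, there are fewer than $2^{G+1}$ choices for $z_{s/2}$, and for each $z_\rho$ given $z_{2\rho}$.
So $u$ has at most $2^{(G+1)\log K}$ candidates, and Lemma \ref{chain} needs $2^{\Oh(GK\log K)}$ steps.
This is polynomial if $gK^3\le\log n$.
For $K=128$ it needs $n^{\Oh(1)}$ steps in any case.

\step{When the search succeeds}
Call a good $G$-block $Q^*$ \emph{intact} if $Z(Q')\in\A'$ for all good $g$-blocks $Q'\subseteq Q^*$.
Suppose that $Q^*$ is intact and that no crowded ball is found.
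We claim that for $s=g,2g,4g,\dots,G$ and every good $s$-block $Q\subseteq Q^*$,
\begin{equation}\label{near}
\text{some root of $\Z_s$ is within distance $6s+6\Gamma$ of $\rt(Q)$.}
\end{equation}
For $s=G$ this shows that the search returns a crew.

For $s=g$ the claim holds by definition, so let $s\ge2g$.
If $Z(Q')$ meets a crew of $\Z_s$ for some good $g$-block $Q'\subseteq Q$, then \eqref{near} holds, because $(2s+\Gamma)+\Gamma+(4s+4\Gamma)=6s+6\Gamma$.
Assume that this is not the case.
We show that $u:=\rt(Q)$ would still succeed, contradicting the construction of $\Z_s$.

Follow the walk of Lemma \ref{walk} in $Q$, starting at $u$.
Move to a uniformly random child when the level increases, and to the parent when it decreases.
Suppose that the $i$-th visit is at node $v$ on level $e$.
By Lemma \ref{walk}(c), the $g$-block that ends on level $e$ and contains $v$ is good and lies in $Q$.
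Let $Z_i$ be its crew, for $i=1,\dots,k$.

First, $Z_i$ is a candidate for $u$.
The first condition is clear.
For the second, let $e'$ be the level that Lemma \ref{walk}(c) provides for $\rho$, and let $v'$ be a descendant of $v$ on level $e'$.
The $\rho$-block that ends on level $e'$ and contains $v'$ is good and lies in $Q$, so \eqref{near} holds for it by induction.
Go from $\rt(Z_i)$ to $v$, then to $v'$, then to the root of this block, and then to a root of $\Z_\rho$.
The distance is at most
$$(\Gamma+2g)+8\rho+2\rho+(6\rho+6\Gamma)\ \le\ 18\rho+7\Gamma.$$

Second, condition (a) of Lemma \ref{chain} holds.
By Lemma \ref{walk}(a), the sum there is at most
$$2s\,(52+20\log(2L))+2k\,(\Gamma+2g)\ =\ \omega s.$$

Third, we check condition (b).
Let $i<j$, and let $f$ be the amount by which the level of visit $j$ exceeds the smallest level between visits $i$ and $j$.
Given the history up to visit $i$, the root of the $g$-block at visit $j$ is uniformly distributed over $B^{f-g}$ nodes of one level.
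By Lemma \ref{walk}(b), $f-g\ge f/2\ge g(j-i)/16$.
Hence $Z_j$ takes any given value with conditional probability at most
$$2^{3g}\cdot2^{-7g(j-i)}\ \le\ b^{-2(j-i)}.$$

As $2\le k\le g\le b/16$, Lemma \ref{chain} finds a tree with at least $2^{s+k-1}-1\ge2^{s+1}-1$ vertices and height at most $k(pg+\Gamma)+8\omega s=p's$.
This is the desired contradiction.

\step{The new family}
Start with $\A':=\A$.
Whenever the search returns a crew, add it to the new family, remove all crews that it meets from $\A'$, and search again.
The new crews are disjoint.
They have height at most $(p+\Oh(\log L))G$ and diameter at most $58G+36\Gamma\le100G$.

When the search fails, no good $G$-block is intact.
So each good $G$-block $Q$ contains a good $g$-block $Q'$ such that $Z(Q')$ meets a new crew.
Assign this new crew to $Q$.
Its root is within distance $2G+2\Gamma+(58G+36\Gamma)\le100G$ of $\rt(Q)$.

Finally, fix a new crew and the level on which $Q$ ends.
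There are fewer than $2^{G+1}$ choices for $Z(Q')$, at most $G$ for the level on which $Q'$ ends, and then at most $2^{3g}$ for $Q'$.
The block $Q'$ determines $Q$.
So the crew is assigned to at most $2^{G+1}\cdot G\cdot2^{3g}\le2^{3G}$ such blocks.
\end{proof}

\subsection{Putting the stages together}

\begin{proof}[Proof of Theorem \ref{growth}]
We work inside $U$.
If $a-1$ vehicles share a position, we are done.
Otherwise $w>0$, and $w$ lies between $c(u,v)$ and $n\,c(u,v)$ for the longest edge $(u,v)$ of an optimum tree.
We try all positive values $2^ic(u,v)$ with $0\le i\le\lceil\log n\rceil$ and keep the lowest tree found.
The running time is polynomial for every guess.
So we may assume that we know an upper bound on $w$ that is at most $2w$, and we call it $w$ again.

Let $H:=128\log a$.
Then $2^{484H}\le a^{4^8}$, so Lemma \ref{regular} applies and $H\le\log n$.

We begin with $g:=128$.
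Greedily choose disjoint sets of $2^{g+1}-1$ vehicles, each within distance $2g$ of a common vehicle, as long as possible.
Put a complete binary tree on each set; its height is at most $4g^2$.
Every good $g$-block meets a chosen set, and blocks ending on the same level are disjoint.
So this is a $g$-family of constant price.

While $128g\le H$, apply Lemma \ref{stage} and replace $g$ by $Kg$.
Here $K$ is the largest power of two not exceeding
$$\min\{g,\ y^{1/3},\ H/g\},\qquad\text{where } y:=(\log n)/g,$$
or 128 if that is larger.
If the minimum is $g$, then $g$ is squared.
If it is $y^{1/3}$, then $K\ge y^{1/4}$, so $\log y$ shrinks to at most $\frac34$ of its value.
If it is $H/g$, this is the last stage.
Since $g$ and $y$ lie between 128 and $\log n$ at the start of each stage, there are $\Oh(\log\log\log n)$ stages.
Each adds $\Oh(\log L)=\Oh(\log\log\log n)$ to the price.

In the end we have $\log a<g\le H$ and price $p=\Oh((\log\log\log n)^2)$.
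The family is nonempty because level $H$ is $g$-good.
Any of its crews has at least $a-1$ vertices and height at most $pH$, which is $2pw$ before scaling.
\end{proof}

\section{Starting All Vehicles}\label{sec:all}

Let $T^*$ be an optimum relay tree, with makespan $\Delta>0$.
All distances are at most $2\Delta$, so we can double the number of running vehicles in time $2\Delta$.
It therefore suffices to start a constant fraction of $V$ in time $\Oh(\alpha\Delta)$.

We use crews of about $\log\log n$ different sizes, the largest first.
We cannot afford time $\Delta$ for each size, so the crews must be arranged along $T^*$.
We find such an arrangement by dynamic programming.
This works because $T^*$ is spanning: a constraint that excludes a small fraction of $V$ excludes only a small fraction of $T^*$.

Let $m_k:=2^{4^k}$, so $m_{k+1}=m_k^4$.
If $n<m_{12}$, doubling suffices.
Otherwise let $t\ge11$ be the largest index with $m_{t+1}\le n$.

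\subsection{Crews of each size}

By Lemma \ref{split} there are partitions $\X_{t+1},\X_t,\dots,\X_8$ of $T^*$, each refining the one before, such that the pieces in $\X_i$ have at least $m_i$ and fewer than $3m_i$ vertices.
Let $v\in V$ be uniformly random.
Let $X_i\in\X_i$ be the piece containing $v$, and let $y_i:=\rt(X_i)$.
Let $\lambda_i$ be the expected distance in $T^*$ from $y_i$ to $y_{i-1}$.
The vertices $y_i$ lie in order on one path from the root, so $\sum_i\lambda_i\le\Delta$.

For a point $u$ and a crew $Z$, let $\key(u,Z):=c(u,\rt(Z))+h(Z)$.

\begin{lemma}\label{crews}
For $k=11,\dots,t+1$ we can compute in polynomial time a family $\Z_k$ of disjoint crews with $m_{k-11}-1$ vertices each, such that there is a crew $Z_k\in\Z_k$, depending on $v$, with the following properties.
\begin{enumerate}[(a)]
\item $\E[\key(y_{k-2},Z_k)]\le(2+4\alpha)\lambda_{k-2}$.
\item For each $Z\in\Z_k$, at most $3\sqrt{m_{k-1}}$ vertices $v$ have $Z_k=Z$.
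\end{enumerate}
\end{lemma}

\begin{proof}
Let $a:=m_{k-11}$, so $a^{4^8}=m_{k-3}$.
Starting from $V$, and as long as at least $m_{k-3}$ vehicles remain, apply Theorem \ref{growth} to them and remove the resulting crew.

The \emph{head} of a piece $X\in\X_{k-2}$ is a subtree formed by $m_{k-3}$ vertices that are closest to $\rt(X)$ along $T^*$.
The pieces of $\X_{k-3}$ that meet the head cover fewer than $3m_{k-3}^2\le|X|/2$ vertices.
For every other piece of $\X_{k-3}$ in $X$, the path from $\rt(X)$ to its root is at least as long as the head is high.
So the head of $X_{k-2}$ has expected height at most $2\lambda_{k-2}$.

Every head meets some crew.
Let $Z_k$ be the first crew that meets the head of $X_{k-2}$, and let $h$ be the height of this head.
The whole head was available when $Z_k$ was computed, so $h(Z_k)\le\alpha h$.
Hence $\key(y_{k-2},Z_k)\le h+2h(Z_k)\le(1+2\alpha)h$, which gives (a).
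A crew meets fewer than $a$ heads, and $3am_{k-2}\le3m_{k-2}^2=3\sqrt{m_{k-1}}$.
This gives (b).
\end{proof}

\subsection{Plans}

Let $J:=4^{12}$ and $n_k:=m_k/m_{k-1}$.
Crews from different families $\Z_k$ count as different, even if they share vehicles.
We deal with such overlaps in Section \ref{sec:execute}.

\begin{definition}[Plan]
A \textbf{10-plan} at $u\in V$ consists of $u$ alone and has duration 0.
For $11\le k\le t$, a \textbf{$k$-plan} at $u$ consists of $2n_k$ \textbf{own} crews from $\Z_k$ and of $n_k$ \textbf{subplans}, which are $(k-1)$-plans.
No crew may occur twice in it.
Its \textbf{duration} is
$$2J\,\max_Z\key(u,Z)\ +\ \max_{\Pi}\,\bigl(c(u,u_\Pi)+\dur(\Pi)\bigr),$$
where $Z$ ranges over its own crews, $\Pi$ ranges over its subplans, and $\Pi$ is a plan at $u_\Pi$.
\end{definition}

A $k$-plan contains $2m_k/m_{i-1}$ crews from $\Z_i$ for $11\le i\le k$, and at most $m_k$ crews in total.

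\begin{lemma}\label{plan}
Given sets $F_k\subseteq\Z_k$ of forbidden crews with $|F_k|\le2n/m_{k-1}$ for $k=11,\dots,t$, we can compute in polynomial time a $t$-plan of duration $\Oh(\alpha\Delta)$ that contains no forbidden crew.
\end{lemma}

\begin{proof}
In round $k=11,\dots,t$ we go through all $u\in V$ and try to build a $k$-plan $\Pi_k(u)$.
A crew is \emph{saturated} if it occurs in $m_{k+1}$ of the $k$-plans built so far.
It is \emph{available} if it is not forbidden, not saturated, and not yet part of the plan under construction.

First choose, $2n_k$ times, an available crew $Z\in\Z_k$ with minimum $\key(u,Z)$.
Then choose, $n_k$ times, a plan $\Pi_{k-1}(u')$ all of whose crews are available and that minimizes $c(u,u')+\dur(\Pi_{k-1}(u'))$.
If some choice is impossible, $u$ gets no plan.
We regard a missing plan as having no crews and infinite duration.
In the end we output a $t$-plan of minimum duration.

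\step{Few options are blocked}
Let $\epsilon_k:=m_{k-1}^{-1/8}$.
At the end of round $k$, at most $nm_k/m_{k+1}=n/m_k^3$ crews are saturated.
Each crew occurs in at most $m_k$ of the plans $\Pi_{k-1}(u')$, and each $u'$ equals $y_k$ for fewer than $3m_k$ vertices $v$.
So $\Pi_{k-1}(y_k)$ contains one of these saturated crews with probability at most $3/m_k$.
By Lemma \ref{crews}(b), $Z_k$ is saturated or forbidden with probability at most $9/\sqrt{m_{k-1}}$.
These two probabilities sum to at most $\epsilon_k^2$.

Call $X\in\X_{k+1}$ \emph{bad} if, given $X_{k+1}=X$, the probability that one of these two events occurs exceeds $\epsilon_k$.
By Markov's inequality, $X_{k+1}$ is bad with probability at most $\epsilon_k$.

Now condition on a piece $X_{k+1}=X$ that is not bad, and consider any choice made for $u=\rt(X)$.
At most $m_k$ crews are already part of the plan under construction, and $|X|\ge m_k^4$.
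So $Z_k$ is one of them with probability at most $3/m_k\le\epsilon_k$.
The same bound holds for the probability that $\Pi_{k-1}(y_k)$ contains one of them.
Hence each of the options $Z_k$ and $\Pi_{k-1}(y_k)$ is open to the algorithm with probability at least $1-2\epsilon_k$.
The option that it chooses is at least as good as every open one.

\step{The duration}
Let $R:=2\,(4J(5+4\alpha)+1)\,\Delta$ and $\varphi_k:=\E[\min\{R,\dur(\Pi_k(y_{k+1}))\}]$, with $\varphi_{10}=0$.
By Lemma \ref{crews}(a),
$$\kappa_k\ :=\ \E[\key(y_{k+1},Z_k)]\ \le\ \lambda_{k+1}+\lambda_k+\lambda_{k-1}+(2+4\alpha)\lambda_{k-2},$$
so $\sum_k\kappa_k\le(5+4\alpha)\Delta$.

In a piece that is not bad, the key of each chosen crew is at most $1/(1-2\epsilon_k)\le2$ times the conditional expectation of $\key(y_{k+1},Z_k)$.
Likewise, for each chosen subplan, $\min\{R,\,c(u,u')+\dur(\Pi_{k-1}(u'))\}$ is at most $1/(1-2\epsilon_k)$ times the conditional expectation of this quantity for $u'=y_k$.
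This includes the case that the best open option is a missing plan.
Charging $R$ for bad pieces, we get
$$\varphi_k\ \le\ \epsilon_kR+4J\kappa_k+\frac{\lambda_{k+1}+\varphi_{k-1}}{1-2\epsilon_k}.$$
Since $\sum_k\epsilon_k\le\frac18$, we have $\prod_k(1-2\epsilon_k)^{-1}\le\frac43$.
Therefore $\varphi_t\le\frac43\bigl(\frac R8+\frac R2\bigr)<R$, and some $t$-plan has duration less than $R$.
\end{proof}

\subsection{Executing the plans}\label{sec:execute}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N:=\lfloor n/m_t\rfloor$.
Apply Lemma \ref{plan} $N$ times, each time forbidding the crews of the plans found before.
At most $N\cdot2m_t/m_{k-1}\le2n/m_{k-1}$ crews of $\Z_k$ are ever forbidden, as required.
We obtain $N$ plans in which no crew occurs twice.
Together they contain $N_k:=Nm_t/m_k$ $k$-plans, counted with multiplicity.

A vehicle at a point $u$ can use crews from $\Z_k$ in rounds.
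In each round, every vehicle at $u$ drives to a new crew and starts it, and then all vehicles return to $u$.
A round takes at most twice the largest key, and it multiplies the number of vehicles by $m_{k-11}$.
Since $m_{k-11}^J=m_{k+1}$, we can obtain any number $q\le m_{k+1}$ of vehicles in $J$ rounds, given $q$ unused crews.
We always stop at exactly the number that we need.

We first obtain $N\le m_{t+2}$ vehicles at $r$, using the $N$ crews of $\Z_{t+1}$ with smallest $\key(r,\cdot)$.
By Lemma \ref{crews}(b), any $N$ crews include $Z_{t+1}$ with probability at most $3/\sqrt{m_t}\le\frac12$.
So these crews exist, and their keys are at most $2\,\E[\key(r,Z_{t+1})]=\Oh(\alpha\Delta)$.
One vehicle then drives to each $t$-plan.

For $k=t,\dots,11$ we now decide what happens at the $k$-plans that are reached.
Call a crew of $\Z_k$ \emph{spoiled} if we have already decided to start one of its vehicles as part of a crew from some $\Z_i$ with $i>k$.
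If more than $n_k$ own crews of a plan are spoiled, the plan \emph{fails}.
Otherwise we use its unspoiled own crews to obtain exactly $n_k$ vehicles, and we send one to each subplan.
No vehicle is started twice.
By the definition of duration, all of this ends by time $\Oh(\alpha\Delta)$.

The families $\Z_i$ with $i>k$ start fewer than $N_k$ vehicles, and each of these spoils at most one crew of $\Z_k$.
So fewer than $N_k/n_k$ of the $k$-plans fail.
All $k$-plans contain equally many 10-plans.
Hence we lose at most a fraction $\sum_{k\ge11}1/n_k\le\frac12$ of the 10-plans.
Each of the others is reached by a vehicle of its own.
So at least $N_{10}/2\ge n/(4m_{10})$ vehicles are running, and a constant number of doubling rounds starts the rest.
\end{proof}

\section{Back to Deliveries}\label{sec:deliveries}

Let $\mst$ be the length of a minimum spanning tree on $r$ and the destinations.
We use the following facts from \cite[Corollary 9 and Lemma 15]{HKV}.
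If some schedule has delay at most $\Delta$, then $|P|\le\Delta$, every destination is within distance $\Delta$ of $r$, and every such schedule uses at least
$$q\ :=\ \Bigl\lceil\frac{\frac12\mst+|P|\delta}{\Delta}\Bigr\rceil$$
vehicles.
These facts apply to a parked fleet, which only restricts the set of schedules.
In particular $q\le n+1$.

\begin{proof}[Proof of Theorem \ref{deliveries}]
A schedule with delay at most $\Delta$ reaches every parked vehicle by time $\Delta$, and each of its subtours begins at the position of a distinct parked vehicle.
So the freeze-tag instance has makespan at most $\Delta$.
Compute a relay tree by Theorem \ref{main} and reduce it to $q-1$ vertices.
This gives $q$ running vehicles after travel time $\Oh(\alpha\Delta)$.

Take a path of length at most $2\,\mst$ through all destinations.
Give each item the weight $\delta$ plus the length of the edge entering it.
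The total weight is at most $4q\Delta$.
Put an item into group $i$ if the weight up to and including this item lies in $(4(i-1)\Delta,4i\Delta]$.
The $i$-th vehicle drives to the first item of group $i$, which takes time at most $2\Delta$.
It then delivers the group in time at most $4\Delta+\delta\le5\Delta$.
We omit hand-overs that have no items in one of their branches.

On the path to any item, each hand-over takes at most as much time as there are items in the other branch.
These branches are disjoint, so the hand-overs add at most $|P|\le\Delta$.
Hence the delay is $\Oh(\alpha\Delta)$, and we use at most $q$ vehicles.
\end{proof}

\appendix
\section{Degree-bounded trees of small diameter}\label{sec:degree}

We prove Corollary \ref{degree}.
We may assume $3\le\beta_v\le n$.
Park $\beta_v-2$ vehicles at each point $v$, and let $r$ be any point.
This instance has at most $n^2$ vehicles.

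Consider an optimum spanning tree, with diameter $D^*$, and root it at a leaf.
Then each $v$ has at most $\beta_v-1$ children, and $\beta_v-1$ vehicles can leave $v$ once it is reached.
Driving from $r$ to the leaf and then following the tree gives makespan at most $2D^*$.
So Theorem \ref{main} yields routes with makespan $\Oh(\alpha D^*)$.

Order the arrivals by time, breaking ties so that each arrival comes after those that it depends on.
Shortcut the route of each vehicle so that it contains only its starting point and the points other than $r$ that it is the first to reach.
Every point other than $r$ is now entered exactly once, from a point that comes earlier in this order.
So the edges form a spanning tree.
The path from $r$ to $v$ in this tree is no longer than the time of the first arrival at $v$.
Hence the diameter is $\Oh(\alpha D^*)$.
Only the $\beta_v-2$ vehicles parked at $v$ and the first vehicle at $v$ can leave $v$, so its degree is at most $\beta_v$.

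\end{document}
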